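# Stable sets in graphs excluding a planar odd minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every planar graph $H$, we construct in polynomial time an extended formulation of the stable set polytope of any graph with no odd $H$-minor. Hence the maximum weight stable set problem is polynomial on these graphs. This proves a conjecture of Fiorini, Kober and McFarland. It also characterizes the odd-minor-closed classes whose stable set polytopes have polynomial extension complexity, and gives compact formulations for all graphs of bounded odd cycle packing number.

## 1. Introduction

A graph $H$ is an *odd minor* of $G$ if $G$ contains disjoint, properly 2-coloured trees $T_v$, $v\in V(H)$, such that for every edge $uv$ of $H$ a monochromatic edge of $G$ joins $T_u$ to $T_v$. The stable set problem is NP-hard on planar graphs [17]. Choi, Gorsky, Kim, McFarland and Wiederrecht [5] asked for which planar $H$ it is polynomial on graphs with no odd $H$-minor. Fiorini, Kober and McFarland [15] conjectured that the answer is every planar $H$.

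**Previous results.** The strongest known polynomial algorithms cover:

- graphs with no odd $K_4$-minor (Gerards [19]);
- graphs with a bounded number of disjoint odd cycles, which is the case where $H$ is a disjoint union of triangles (Fiorini, Joret, Weltge and Yuditsky [14]);
- more generally, graphs of bounded odd-cycle-packing treewidth [5];
- graphs given with an embedding of bounded genus that has a bounded number of disjoint odd faces [15].

Each of these classes excludes a planar odd minor. For graphs with at most $k$ disjoint odd cycles, polynomial-size extended formulations were known when $k\le1$ [7] or when the genus is also bounded [6].

**Theorem 1.** *For every planar graph $H$ there is a polynomial-time algorithm that, given a graph $G$ with no odd $H$-minor, constructs an extended formulation of the stable set polytope $\mathrm{STAB}(G)$. In particular, a maximum weight stable set of $G$ can be found in polynomial time.*

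Stable set polytopes of planar graphs have superpolynomial extension complexity [1]. We therefore obtain a dichotomy.

**Corollary 2.** *The stable set polytopes of an odd-minor-closed class have polynomial extension complexity if and only if the class omits a planar graph. Unless $\mathrm P=\mathrm{NP}$, the same condition characterizes polynomial solvability of the maximum weight stable set problem.*

The degree of the polynomial depends on $H$. To my knowledge, the polyhedral statement is new even for graphs without three disjoint odd cycles.

**Method.** Our approach resembles the slicing argument that Bianchi, Nasini, Tolomei and Torres [4] apply to circular covering problems, following [3, 11]. After a change of variables, their constraints become difference constraints once one integer linear form is fixed. That form enters each circuit through its winding number, and the integer hull is the convex hull of the slices along it.

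On a bipartite piece of a graph, a change of signs turns stable set constraints into difference constraints. When such pieces tile a surface, apart from a few clusters of defects, only boundedly many winding forms obstruct a global solution. We slice along these forms. Our slices need not be integral, so we build their hulls recursively (Sections 2 and 3). We then show that many scattered defects force every small planar graph as an odd minor (Sections 4–6).

The view of stable sets as curves with homology constraints comes from [6] and is extended in [15]. Dynamic programming over curves that end in vortices comes from [14]. The graph-minor results we use are stated as Facts.

"Bounded" and "polynomial" always refer to fixed values of the parameters. The *size* of a formulation counts its variables, its constraints and the bits of its nonzero coefficients.

## 2. Three polyhedral lemmas

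A *system* on a finite set $V$ of variables is a set of constraints $\pm z_u\pm z_v\ge0$. A *solution* is a vector $z\in\{\pm1\}^V$ satisfying them. Under $z=\mathbf 1-2x$, the stable sets of a graph are the solutions of $z_u+z_v\ge0$, one constraint for each edge $uv$.

Some bounded sets $X\subseteq V$ are declared *tracked*. The vector $\mu(z)$ lists the indicators of $z|_X=\alpha$, for all tracked $X$ and all $\alpha\in\{\pm1\}^X$. The *polytope of the system* is the convex hull of the points $(z,\mu(z))$ over all solutions. Subsets of tracked sets, and single variables, can be regarded as tracked, since their indicators are affine functions of these coordinates.

**Lemma 3.**

(a) *Suppose two systems share exactly the variables in $X$, and both track $X$. Equating the indicators for $X$ in their formulations gives a formulation for their union.*

(b) *At the cost of a bounded factor in size, one more bounded set can be tracked. Likewise, for bounded $X$, a formulation for the graph $G-X$ gives one for $G$ with $X$ tracked.*

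*Proof.* (a) Two distributions on solutions with the same marginal on $X$ can be coupled to agree on $X$. (b) Each feasible assignment to $X$ determines a face of the given polytope. Apply Balas's formulation [2] for the convex hull of their union. ∎

The next lemma extends [6, Proposition 49]. Fix a set $V^*\subseteq V$ containing all sets declared tracked. A *relaxed solution* is a vector of odd integers that satisfies the constraints and is $\pm1$ on $V^*$.

**Lemma 4.** *Let $(\bar z,\bar\mu)$ be a convex combination of points $(z,\mu(z))$ given by relaxed solutions. If $\bar z\in[-1,1]^V$, then $(\bar z,\bar\mu)$ lies in the polytope of the system.*

*Proof.* Use induction on $|V\setminus V^*|$. Let $P_N$ be the hull of the points given by relaxed solutions with $\|z\|_\infty\le N$. We may assume that $(\bar z,\bar\mu)$ is a vertex of the intersection of $P_N$ with the box. Put $I=\{v\notin V^*:\bar z_v=\pm1\}$.

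If $I=\emptyset$, all tight box constraints are valid for $P_N$. The point is then a vertex of $P_N$ inside the box, so it comes from a solution.

Otherwise delete $I$ and the constraints involving it. By induction, the projected point is a convex combination, with positive weights, of solutions of the smaller system. Extend each of them by $\bar z|_I$. Consider a deleted constraint $az_u+bz_v\ge0$ with $u\in I$. It holds if $a\bar z_u=1$. If $a\bar z_u=-1$, then $b\bar z_v=1$, so $bz_v=1$ in every extended vector and the constraint again holds. ∎

For the slicing lemma, we are given a list of *atoms*. An atom $a$ has a nonempty polytope $P_a$, given by inequalities, an integer *charge* vector $\ell_a$, and a *winding* vector $\omega_a\in\mathbb Z^d$. For a multiset $S$ of atoms, let $\ell(S)$, $\omega(S)$ and $P(S)$ be the corresponding sums, the last being a Minkowski sum. Call $S$ *$c$-narrow* if $\|\ell(S)\|_1\le c$ and $S$ is either one atom or the disjoint union of two $c$-narrow multisets.

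**Lemma 5.** *Fix $c$ and $d$. Given $r$ and $\omega^*$, a formulation of*
$$\operatorname{conv}\bigcup\{P(S): S\text{ is $c$-narrow},\ |S|=r,\ \ell(S)=0,\ \omega(S)=\omega^*\}$$
*can be constructed in time polynomial in the input size, $r$, and $W=\max_a\|\omega_a\|_\infty$.*

*Proof.* We turn a dynamic program into a linear program, as in [22]. A *state* is an integer triple $(\ell,\omega,j)$ with $\|\ell\|_1\le c$, $1\le j\le r$ and $\|\omega\|_\infty\le jW$. There are polynomially many states. The *rules* are $s\to a$ for $s=(\ell_a,\omega_a,1)$, and $s\to s's''$ for $s=s'+s''$. The multisets in the statement are exactly those derivable from $s^*=(0,\omega^*,r)$.

Give each rule a nonnegative variable weight. For each state $s$, require that the weight of the rules expanding $s$ equal the weight of its occurrences on right-hand sides, plus $1$ if $s=s^*$. Let $\lambda_a$ be the weight of the rule producing $a$. Add the linear conditions $y=\sum_a y_a$ and $y_a\in\lambda_aP_a$.

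Every derivation gives feasible weights. Conversely, given feasible weights, expand $s^*$ at random, choosing rules in proportion to their weights. By downward induction on $j$, the expected number of uses of each rule equals its weight. Writing $y_a=\lambda_ap_a$ with $p_a\in P_a$, we get $y=\mathbb E\sum_{a\in S}p_a$. ∎

## 3. Surface systems with clustered defects

A *triangulation* is a simple graph with at least four vertices that triangulates a connected closed surface. Triangulations are 3-connected. We call their faces *triangles*.

A *surface system* with parameters $g,b$ has a triangulation $T$ of Euler genus at most $g$ and a set $R$ of *red* vertices, which mark the defects. Its variables are the vertices of $T$, a set $V^+$ of extra variables, and a private set $I_t$ for each triangle $t$. Each triangle has signs $\varepsilon_t:V(t)\cup I_t\to\{\pm1\}$ and some constraints
$$\varepsilon_t(u)z_u\le\varepsilon_t(v)z_v,\qquad u,v\in V(t)\cup I_t. \tag{1}$$
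There are no other constraints. We require the following.

- **(S1)** If triangles $t,t'$ share an edge $uv$ whose ends are not both red, then $\varepsilon_t(u)\varepsilon_t(v)=\varepsilon_{t'}(u)\varepsilon_{t'}(v)$.
- **(S2)** Each vertex $v$ has a *bag* $\beta(v)\ni v$ of size at most $b$. For red $v$, the bag is tracked and lies in $R\cup V^+$. For other $v$, it is $\{v\}$. For each $x\in V(T)\cup V^+$, the set $\{v:x\in\beta(v)\}$ is nonempty and connected in $T$.

Write $\beta(X)=\bigcup_{v\in X}\beta(v)$.

**Proposition 6.** *Fix $g,b,k,m,\rho$. Suppose we are given a surface system and a partition $V(T)=U\sqcup K\sqcup O$ such that:*

- *$U$ has no red vertex and no neighbour in $O$;*
- *each component of $T[O]$ has at most $k$ neighbours;*
- *the simple graph $J$ obtained from $T[K\cup O]$ by contracting these components is nonempty, has no isolated vertex, and is covered by $m$ balls of radius $\rho$.*

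*Let $\mathcal A$ be a set of triangles avoiding $O$ that includes all triangles meeting $U$. Consider the constraints of $\mathcal A$, on the variables $U\cup\beta(K)\cup\bigcup_{t\in\mathcal A}I_t$. Track $\beta(v)$ for $v\in K$, and $\beta(N(C))$ for each component $C$ of $T[O]$. A formulation for this system can be constructed in polynomial time.*

*Proof.* Put $V^*=\beta(K)$, which is disjoint from $U$. Call an edge *inner* if it has an end in $U$.

**The frame.** Give the vertex of $J$ representing $C$ the bag $\beta(N(C))$. Draw $J$ in the surface by performing the contractions in a small neighbourhood of $T[O]$. This does not disturb the triangles of $\mathcal A$.

Define a graph $F$ with node set $E(J)$. At each vertex of $J$, join the incident edges into a path in their rotation order. Then $F$ has maximum degree at most $4$ and at most $m$ components. Give the node $e=uv$ the bag $\beta(e)=\beta(u)\cup\beta(v)$. By (S2), the bags containing a given variable of $V^*$ form a connected set in $J$, and hence in $F$.

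**Difference coordinates.** Fix a corner $o_t$ of each $t\in\mathcal A$. Encode a solution $z$ by $y=(z|_{V^*},\mu(z),(d^t)_{t\in\mathcal A})$, where
$$d^t_v=\tfrac12\big(\varepsilon_t(v)z_v-\varepsilon_t(o_t)z_{o_t}\big),\qquad v\in V(t)\cup I_t. \tag{2}$$
Constraint (1) becomes $d^t_u\le d^t_v$, which is preserved under addition.

Orient the edges of $T$ arbitrarily. For a side $e=uv$ of $t$, define the *flux* $q(t,e)=\varepsilon_t(u)(d^t_u-d^t_v)$. For an encoded solution,
$$q(t,e)=\tfrac12\big(z_u-\varepsilon_t(u)\varepsilon_t(v)z_v\big). \tag{3}$$

**Decoding.** Choose a forest $\Phi$ of inner edges that covers $U$ and has exactly one vertex of $K$ in each component. Given any vector $y$, extend $z$ from $V^*$ to $U$ by imposing (3) along $\Phi$, using one fixed triangle for each edge. Then define $z$ on each $I_t$ by (2). This is a linear map $\Lambda:y\mapsto(z,\mu)$ that inverts the encoding.

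The spanning subgraph $\Phi\cup T[K\cup O]$ has at most $m$ components. By Euler's formula, the duals of the edges outside a spanning tree of $T$ form a graph of cycle rank at most $g$. Hence there is a set $D$ of at most $g+m-1$ inner edges such that the duals of the inner edges outside $\Phi\cup D$ form a forest $\Psi$.

**Atoms.** There are two kinds, and all coordinates not mentioned are zero.

- A *triangle atom* is a triangle $t\in\mathcal A$ with a $\pm1$ assignment to its corners that extends to a solution of the constraints of $t$. Its polytope is the hull of the vectors $d^t$ of all such extensions. This is an affine image of a face of a polytope given by $0\le x\le1$ and constraints $x_u\le x_v$. That system is totally unimodular, so we have an explicit description.
- A *frame atom* is a node $e$ of $F$ with a $\pm1$ assignment to $\beta(e)$. Allocate each variable of $V^*$ and each tracked set to one node whose bag contains it. The polytope of the atom is the single point recording the values and indicators allocated to $e$.

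We impose the following *local equations* on a multiset of atoms.

1. For each inner edge $e$ with triangles $t,t'$, we require $q(t,e)=q(t',e)$.
2. For each $t\in\mathcal A$ and each side $e$ of $t$ inside $K$, we require (3). Its right-hand side is summed over the frame atoms at node $e$.
3. For each edge $ee'$ of $F$ and each assignment to $\beta(e)\cap\beta(e')$, equally many atoms at $e$ and at $e'$ extend that assignment.

We also impose at most $g+2m$ *global equations*.

4. One chosen node in each component of $F$ carries exactly one atom.
5. For each $e\in D$ and one triangle containing it, (3) holds for the decoded vector $z$.

Each atom contributes a fixed amount to each equation, because fluxes depend only on corner coordinates. After doubling the equations in item 5, these contributions are polynomially bounded integers. Take the local contributions as $\ell_a$ and the global ones as $\omega_a$. The equations then read $\ell(S)=0$ and $\omega(S)=\omega^*$.

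**Claim A.** *If $S$ satisfies the equations, every vertex $y$ of $P(S)$ decodes to $(z,\mu(z))$ for a relaxed solution $z$.*

By items 3 and 4, each node of $F$ carries exactly one atom, and adjacent atoms agree. They therefore define one $\pm1$ assignment to $V^*$, with the correct indicators. Each $d^t$ is integral, vanishes at $o_t$, and satisfies its difference constraints. All decoded values are thus odd integers.

Equation (3) holds on sides inside $K$ by item 2. It holds on both sides of each edge of $\Phi\cup D$, by (S1) and item 1. On a side $uv$ of $t$, it says that $\varepsilon_t(x)z_x-2d^t_x$ has the same value at $x=u$ and $x=v$. So if it holds on two sides of $t$, it holds on the third. Removing leaves of $\Psi$ one at a time proves (3) on every side of every triangle of $\mathcal A$. Hence (2) holds throughout, and (1) follows. This proves Claim A.

**Claim B.** *For some bounded $c$, the encoding of every solution lies in $P(S)$ for a $c$-narrow set $S$ of $|\mathcal A|+|V(F)|$ atoms satisfying the equations.*

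At each triangle of $\mathcal A$ and each node of $F$, take the atom determined by the solution. Only narrowness needs proof.

Each local equation receives either no nonzero contribution or exactly two, equal to $+1$ and $-1$. In the second case, join the two atoms by an edge. This gives a graph $\Gamma$ on $S$ of maximum degree at most $6$. For $S'\subseteq S$, the number $\|\ell(S')\|_1$ is the number of edges leaving $S'$.

A triangle atom has nonzero flux on zero or two sides. So $\Gamma$ consists of $F$, paths of triangle atoms with ends in $F$, and some separate cycles and isolated vertices. Draw each node of $F$ at the midpoint of its edge of $J$, and draw the edges of $F$ closely alongside $J$. Draw the paths as segments joining midpoints of sides of triangles. These curves cross neither each other nor $J$.

Discard the separate cycles and isolated vertices, suppress the remaining triangle atoms, and add the subdivided graph $J$. The resulting embedded graph is covered by $m$ balls of radius $2\rho+1$. Connected graphs of bounded genus and diameter have bounded treewidth [12]. Hence $\Gamma$ has bounded treewidth.

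Take a rooted binary tree decomposition of $\Gamma$ of bounded width, and assemble $S$ from the leaves upward, adding each atom at its highest bag. At every step, all edges leaving the assembled set meet one bag. Their number is therefore bounded. This proves Claim B.

Apply Lemma 5, map the result by $\Lambda$, and add $-1\le z\le1$. By Claim B, the resulting polytope contains the polytope of the system. By Claim A and Lemma 4, the two are equal. ∎

## 4. Surface systems with no large red minor

A minor is *$M$-rooted* if each of its branch sets meets $M$. A *red minor* is an $R$-rooted minor. We show that scattered red vertices give a red minor of large treewidth.

Recall that a *tangle* of order $\theta$ chooses a small side of every separation of order less than $\theta$. No three small sides may cover the graph, and no small side may contain all vertices. We need three notions for a tangle in a triangulation.

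- It is *respectful* if every simple closed curve that meets the graph only in vertices, and in fewer than $\theta$ of them, bounds a closed disc whose content is the small side.
- A vertex set $Z$ is *free* if it lies in no small side of a separation of order less than $|Z|$.
- Two distinct faces are *close* if the vertex–face incidence graph has a closed walk $W$ of length less than $2\theta$ such that each of the two faces lies on $W$ or in the small disc of a cycle contained in $W$.

**Fact A** ([23, (3.2)]; see [21, Theorem 5.9]). *Fix a surface and an integer $h$, and let $\theta$ be sufficiently large. Suppose a triangulation of the surface has a respectful tangle of order $\theta$. Take $h$ vertex-disjoint triangles with free vertex sets, no two of them close. Every pairing of their corners that can be realized by disjoint arcs outside these triangles can be realized by disjoint paths in the graph.*

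Call $M\subseteq V(T)$ *$k$-scattered* if, for every set $X$ of at most $k$ vertices, $T-X$ has a component $\operatorname{big}(X)$ such that no connected subgraph of $T-\operatorname{big}(X)$ contains two vertices of $M$.

Every component of $T-\operatorname{big}(X)$ meets $X$. So $\operatorname{big}(X)$ contains all but at most $k$ vertices of $M$. If $|M|>3k$, then any three big components intersect, and $X\subseteq X'$ implies $\operatorname{big}(X')\subseteq\operatorname{big}(X)$.

**Lemma 7.** *For all $g,w$ there are $k,m$ such that every triangulation of Euler genus at most $g$ with a $k$-scattered set $M$ of size at least $m$ has an $M$-rooted minor of treewidth at least $w$.*

*Proof.* Fix a cubic planar graph $L$ of treewidth at least $w$. Let $\theta\ge3$ satisfy Fact A for $h=|V(L)|$ and all surfaces of Euler genus at most $g$. Use induction on $g$. Let $k',m'$ work for genus $g-1$ and treewidth $w+2\theta+2$, with $k'=m'=0$ if $g=0$. Put $k=k'+\theta+2$ and $m=m'+3k+h$.

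*Case 1: some cycle $C$ of length at most $\theta$ bounds no disc disjoint from $\operatorname{big}(V(C))$.*

Cut along $C$ and cap each boundary cycle with a cone. Let $T'$ be the resulting triangulation that contains $\operatorname{big}(V(C))$. Its Euler genus is smaller. Let $Y$ consist of its cone points and its copies of vertices of $C$, so $|Y|\le2\theta+2$.

The set $M'=M\cap\operatorname{big}(V(C))$ is $k'$-scattered in $T'$. Indeed, given $X'$ with $|X'|\le k'$, put $X=(X'\setminus Y)\cup V(C)$. Choose the component of $T'-X'$ containing $\operatorname{big}(X)$. A connected subgraph avoiding this component gives a connected subgraph of $T-\operatorname{big}(X)$: replace its vertices in $Y$, if there are any, by all of $C$.

Apply induction to $T'$ and $M'$, and delete the branch sets meeting $Y$.

*Case 2: there is no such cycle.*

For a separation of order less than $\theta$ with separator $X$, declare the side avoiding $\operatorname{big}(X)$ small. This is a tangle. It is respectful, because a curve through at least three vertices can be pushed onto a cycle of $T$ through the same vertices, while a curve through at most two bounds a disc with no vertex inside. By 3-connectivity, the vertex set of every triangle is free.

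Choose $h$ vertices of $M$ and a triangle at each. These triangles are disjoint. Otherwise a path on at most three vertices would contain two vertices of $M$, and taking it as $X$ would contradict scatteredness.

Suppose the triangles at $u,v\in M$ are close, witnessed by $W$. The set $X$ of vertices of $T$ on $W$ is connected in $T$ and has size less than $\theta$. Thus $T-\operatorname{big}(X)$ is connected. It contains all vertices in the small discs of cycles of $W$, and hence a corner of each triangle. Adding $u$ and $v$ gives a connected subgraph avoiding $\operatorname{big}(X\cup\{u,v\})$, a contradiction.

Draw $L$ in the surface with the chosen triangles as its vertices and one edge leaving each corner. Fact A gives an $M$-rooted $L$-minor. ∎

In a rooted tree decomposition with bags $B_x$, let $\sigma_x$ be the intersection of $B_x$ with its parent bag, empty at the root. Let $\alpha_x$ be the union of the bags at or below $x$, minus $\sigma_x$.

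**Fact B** ([8, Theorem 1.2]). *For fixed $k$, one can compute in polynomial time a rooted tree decomposition of a connected graph, with nonempty bags, such that:*

- *for each non-root $x$, the set $\alpha_x$ is connected, $N(\alpha_x)=\sigma_x$, and $|\sigma_x|\le k$;*
- *for each $x$, every separation of order at most $k$ has a side containing at most $k$ vertices of $B_x$.*

**Theorem 8.** *Fix $g,b,w$. For surface systems with no red minor of treewidth at least $w$, a formulation can be constructed in polynomial time.*

*Proof.* Take $k$ and $m\ge5k$ from Lemma 7, and apply Fact B to $T$. For a node $x$, form $T_x$ by contracting each component of $T-B_x$. *Mark* the images of the red vertices and the vertices of $\sigma_x$. At the root, also mark one arbitrary vertex. Let $M$ be a maximal set of marked vertices at pairwise distance more than $2k$ in $T_x$.

We claim that $|M|<m+k$. Suppose not. Each vertex of $M$ is in $B_x$ or adjacent to it, so $|B_x|\ge|M|\ge6k$. Let $X\subseteq V(T)$ have size at most $k$. Some component of $T-X$ contains more than $k$ vertices of $B_x$, since otherwise the components could be grouped into a separation violating Fact B. By Fact B again, this component misses at most $k$ vertices of $B_x$.

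The contracted vertices of $T_x$ are pairwise nonadjacent. So any connected subgraph avoiding that component has an image of diameter at most $2k$ in $T_x$. At least $m$ vertices of $M$ have red preimages, and choosing one for each gives a $k$-scattered set. This contradicts Lemma 7 and proves the claim.

Let $L$ be the set of vertices within distance $2k+1$ of $M$ in $T_x$. It contains all marked vertices and their neighbours. Let $O_x$ be the union of the components of $T-B_x$ represented in $L$, and put
$$K_x=(B_x\cap L)\cup N(O_x),\qquad U_x=V(T)\setminus(K_x\cup O_x).$$
This partition satisfies Proposition 6, with $m+k$ balls of radius $2k+2$. Moreover, $\sigma_x\subseteq K_x$. Every component of $T-B_x$ other than the sets $\alpha_y$ of the children $y$ has a neighbour in $\sigma_x$, and so lies in $O_x$.

Process the root, and recursively each child $y$ of a processed node $x$ with $\alpha_y\subseteq O_x$. The sets $U_x\cup K_x$ of the processed nodes form a tree decomposition of $T$, with adhesion sets $\sigma_y$. Assign each triangle to one of these sets containing it. No vertex of $U_x$ is in an adhesion set, so all triangles meeting $U_x$ are assigned to $x$.

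Apply Proposition 6 at each processed node $x$, and also track $\beta(\sigma_x)$ by Lemma 3(b). By (S2), the subsystems on the two sides of the tree edge above $y$ share exactly $\beta(\sigma_y)$. Both ends of that edge track this set. Glue them by Lemma 3(a). Every red vertex lies in some $K_x$, so its bag is tracked. ∎

## 5. A balanced structure lemma

A graph is *$c$-almost embedded* if it is the union of a graph $G_0$, embedded in a surface of Euler genus at most $c$, and at most $c$ disjoint graphs $G_i$ called *vortices*. The vortices have disjoint closed discs, with distinct points $v_{i1},v_{i2},\dots$ in order on the boundary of the $i$th disc. That disc meets $G_0$ exactly in $V(G_0)\cap V(G_i)$, which is a subset of these points. The graph $G_i$ has a path decomposition $X_{i1},X_{i2},\dots$ with bags of size at most $c$, where $v_{ij}\in X_{ij}$ whenever $v_{ij}$ is a vertex. We may assume that each vortex has at least two bags.

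**Fact C** ([25]; algorithm in [9]). *For every $s$ there is $c$ such that every $K_s$-minor-free graph has a tree decomposition whose torsos are $c$-almost embedded after deleting at most $c$ vertices. The decomposition and embeddings can be computed in polynomial time.*

**Fact D** ([18]). *Let $s$ be sufficiently large in terms of $t$. If $G$ has a $K_s$-model and no odd $K_t$-minor, then for some set $X$ with $|X|<8t$, a bipartite block of $G-X$ meets all branch sets disjoint from $X$.*

**Fact E** ([24]; see also [13]). *Let $Z$ be a vertex set, and take a clique model with at least $3|Z|$ branch sets. Suppose no separation $(C_1,C_2)$ of order less than $|Z|$ has $Z\subseteq C_1$ and a branch set disjoint from $C_1$. Then there is a $K_{|Z|}$-model with one vertex of $Z$ in each branch set. Models of fixed graphs, with or without prescribed roots, can be found in polynomial time.*

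The next lemma is a balanced variant of the decomposition in [10]. Its proof cuts off clique minors in the manner of [20].

**Lemma 9.** *Fix $t$. Given an $n$-vertex graph $G$ with no odd $K_t$-minor, one can find in polynomial time sets $A\subseteq B\subseteq V(G)$ such that $|A|$ is bounded, every component of $G-B$ has at most $n/2$ vertices, and one of the following holds.*

(a) *Every block of $G-A$ with at least two vertices in $B$ is bipartite.*

(b) *We also obtain a $c$-almost embedded graph $\hat G\supseteq G[B\setminus A]$ on $B\setminus A$, with $c$ bounded. For each component $C$ of $G-B$, the set $N(C)\setminus A$ is a clique of $\hat G$. The embedded part $G_0$ contains no $K_4$, and each of its 3-cycles bounds a disc face containing no vortex.*

*Proof.* Put $p=8t$, and let $s\ge4p$ satisfy Fact D. If deleting at most $2p$ vertices leaves only components of size at most $n/2$, take these vertices as $A=B$. Assume there is no such set.

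*Step 1: removing clique minors.* Let $G^B$ be $G[B]$ with $N(C)$ made a clique for each component $C$ of $G-B$. Starting from $B=V(G)$, we maintain that these components have size at most $n/2$, and that $G$ contains a model $(I_v)_{v\in B}$ of $G^B$ with $v\in I_v$.

Suppose $G^B$ has a $K_s$-model. Lift it to $G$, and find $X$ and a bipartite block $Q$ as in Fact D by exhaustive search. If all components of $G-X-V(Q)$ have size at most $n/2$, then $X$ and $X\cup V(Q)$ satisfy (a). Otherwise let $D$ be the larger component. It has at most one neighbour in $Q$, so $|X\cup N(D)|\le p$.

Let $S=\{v\in B:I_v\cap N(D)\ne\emptyset\}$. Then $|S|\le p$, and $S$ separates $B\cap D$ from $B\setminus D$ in $G^B$. Some lifted branch set avoids $X\cup N(D)$. It meets $Q$, so it also avoids $D$. Hence $G^B$ has a separation $(B_1,B_2)$ of order at most $p$ with $B\cap D\subseteq B_1$ and a branch set disjoint from $B_1$. Choose one of minimum order, and put $Z=B_1\cap B_2$.

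At least $s-p\ge3p$ branch sets lie in $B_2\setminus B_1$. By minimality and Fact E, $G^B[B_2]$ has a clique model rooted at all of $Z$. Every new component of $G-B_1$ has its neighbours in $Z$. We thus obtain the required model of $G^{B_1}$.

By our assumption, $G-(Z\cup N(D))$ has a component $D'$ with more than $n/2$ vertices. It lies in $D$ and meets $B$, so it meets $B_1$. The new components are therefore disjoint from $D'$, and have size at most $n/2$. Replace $B$ by the smaller set $B_1$ and repeat.

*Step 2: choosing a torso.* Now $G^B$ has no $K_s$-minor, and we apply Fact C to it. For each component $C$ of $G-B$, attach a leaf bag $V(C)\cup N(C)$ to a bag containing $N(C)$. Walk in the tree towards a component of size more than $n/2$ for as long as deleting the current bag leaves one. The walk never reverses and never enters a new leaf. Take its last bag as $B$, with apex set $A$, and let $\hat G$ be its torso minus $A$. This gives (b) except for its last sentence.

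*Step 3: cleaning 3-cycles.* Suppose a 3-cycle $\Delta$ of $G_0$ bounds no disc face free of vortices.

If $\Delta$ does not separate the surface, add its vertices to $A$, cut along it, and cap the holes. This lowers the genus, so it happens boundedly often.

If $\Delta$ separates the surface, no component of $G-A-V(\Delta)$ meets both sides of $\hat G-V(\Delta)$. For one side, the components meeting it have at most $n/2$ vertices in total. Remove that side from $B$ and replace its part of the surface by an empty disc. The new components have their neighbours in $A\cup V(\Delta)$. This lowers $|B|$, the genus or the number of vortices, and raises none of them.

When no such cycle remains, a $K_4$ in $G_0$ would have four faces covering the whole surface. Then $|B\setminus A|=4$, and setting $A=B$ gives (a). ∎

## 6. From a block to a surface system

**Proposition 10.** *Fix a planar graph $H$. Suppose $G$ has no odd $H$-minor and is given with outcome (b) of Lemma 9. Let $Q$ be a 2-connected block of $G-A$ with at least two vertices in $B$. From formulations for the components of $Q-B$, one can construct a formulation for $Q$ in polynomial time. Its size is at most a polynomial in $n$ plus a bounded multiple of their total size.*

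We encode $Q$ by a surface system, and then verify the hypothesis of Theorem 8.

### 6.1 The construction

**Cells.** Let $Y$ consist of the vortex vertices and their neighbours in $\hat G$. Any clique $Z\not\subseteq Y$ of $\hat G$ avoids the vortices. If $|Z|\ge2$, it is therefore an edge or a facial 3-cycle of $G_0$.

For such a clique $Z$, let $Q_Z$ be formed by the edges of $Q$ that have an end in a component $C$ of $G-B$ with $N(C)\setminus A=Z$. Include $Z$ itself if it is an edge of $Q$. The nonempty graphs $Q_Z$ are the *cells*, and their vertices in $B$ are their *terminals*.

Every component of $Q-B$ has at least two neighbours in $Q$. So every component of a cell has at least two terminals. As $|Z|\le3$, each cell is connected and has two or three terminals. An edge of $Q$ outside all cells either lies in $Y$, or meets a component of $Q-B$ whose neighbourhood in $Q$ is a clique of $\hat G[Y]$.

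**The skeleton.** Build a simple embedded graph $S$ as follows.

- Start with the vertices of $G_0$ in $V(Q)\cup Y$, and the edges of $G_0$ inside $Y$.
- For each cell $Q_Z$, draw a small new *cell triangle* in the face $Z$ or in place of the edge $Z$. Join each terminal to its own corner by an edge, called a *leg*.
- In the $i$th vortex disc, draw a path $r_{i1}r_{i2}\cdots$. Join $r_{ij}$ to $v_{ij}$ whenever $v_{ij}$ is a vertex.
- Add a *hub* $h$ adjacent to all $r_{ij}$, and to one vertex of $V(Q)\cap V(G_0)$ if there is one. This needs boundedly many additional handles.

Every vertex of $Y\cap V(G_0)$ is within distance $3$ of $h$. Define $\psi:V(Q)\to V(S)$ to fix the vertices of $G_0$, send the nonterminal vertices of each cell to one corner of its triangle, and send all other vertices to $h$. Then
$$\operatorname{dist}_S(\psi(u),\psi(v))\le6\qquad\text{for all }uv\in E(Q). \tag{4}$$
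It follows that $S$ is connected. It has at least three vertices.

**The triangulation.** Cap all facial walks of $S$ by discs, which does not increase the genus. In each face other than a cell triangle, with boundary walk $a_1\cdots a_l$, insert a cycle $b_1\cdots b_l$ and a vertex $f$. Join $b_j$ to $a_j$, $a_{j+1}$ and $f$. The result is a triangulation $T$ of bounded genus.

**Signs.** Properly colour each bipartite cell with $\pm1$. Give each corner of its triangle the colour of its terminal in that cell, and give a spare corner colour $+1$. The sign of a side of this triangle is the product of the colours of its ends. All other edges of $S$ get sign $+1$.

Inside a filled face, give $a_jb_j$ and $fb_1$ sign $+1$. Determine the other signs successively so that every triangle except possibly $fb_lb_1$ has sign product $+1$. The product on that last triangle equals the product along the boundary walk. If it is $-1$, call the face *negative*, colour $f$ and $b_1$ red, and let this one triangle use the opposite sign on $fb_1$.

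The edge signs of each triangle $t$ now have the form $\varepsilon_t(u)\varepsilon_t(v)$, and (S1) holds.

**Constraints.** For a bipartite cell with triangle $t$, let $I_t$ be its nonterminal vertices and let $\varepsilon_t$ be its colouring. Impose its edge constraints, with corners in place of terminals. These have the form (1). For each leg $uv$, impose $z_u=z_v$ by two constraints (1) in a triangle containing it.

**Bags.** Colour the corners of each nonbipartite cell red, and give each of them the bag consisting of all three.

Also colour $Y\cap V(G_0)$ and all $r_{ij}$ red, and put $V^+=Y\setminus V(G_0)$. For $y\in Y$, the set
$$\varphi(y)=(\{y\}\cap V(G_0))\cup\{r_{ij}:y\in X_{ij}\}$$
is connected in $T$. If $y,y'\in Y$ are adjacent in $\hat G$, then $\varphi(y)$ and $\varphi(y')$ intersect or are adjacent.

Since $\hat G$ has bounded degeneracy, we can order $Y$ so that each vertex has boundedly many later neighbours. Put $y$ in the bags of all vertices of $\varphi(y)$, and of $\varphi(y')$ for each earlier neighbour $y'$. Finally, put every vertex of $T$ in its own bag. The bags are bounded and satisfy (S2). Every clique of $\hat G[Y]$ lies in a bag, as one sees from its first vertex.

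**Recovering $\mathrm{STAB}(Q)$.** Suppose we have a formulation for this surface system, and identify each terminal with its corners.

Each edge of $Q[B]$ not yet represented lies in a tracked bag. Enforce it by setting the indicators of violating assignments to zero. Each component $C$ of $Q-B$ not yet represented has $N_Q(C)$ in a tracked bag. Use Lemma 3(b) to obtain a formulation for $Q[V(C)\cup N_Q(C)]$ tracking $N_Q(C)$, and attach it by Lemma 3(a). Projecting onto $V(Q)$ gives the required formulation.

By Theorem 8, the following lemma completes the proof of Proposition 10.

### 6.2 Red minors give odd minors

**Lemma 11.** *The red minors of $T$ have bounded treewidth.*

We use one more result. The graph $\Gamma_N$ is the triangulated grid on $\{1,\dots,N\}^2$, with one corner joined to all boundary vertices.

**Fact F** ([16]). *For all $g,N$, every connected graph of Euler genus at most $g$ and sufficiently large treewidth can be contracted to $\Gamma_N$.*

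*Proof of Lemma 11.*

**Local subgraphs.** For each vertex $p$ of $T$ at distance more than $10$ from $h$, define a connected subgraph $Q(p)$ of $Q$:

- if $p$ is a vertex of $Q$, take $p$ alone;
- if $p$ is a corner of a cell triangle, take that cell;
- if $p$ was inserted in a face, take the union of the cells whose triangles meet the boundary of that face.

In the last case the boundary is within distance $3$ of $p$, so it consists of legs and sides of cell triangles. This is why the union is connected.

By construction, $\psi$ maps $Q(p)$ to within distance $5$ of $p$, and $Q(p)$ contains $\psi^{-1}(p)$. Adjacent vertices have intersecting subgraphs.

If $p$ is red, then $Q(p)$ is nonbipartite. This is clear for a corner. For a face, a proper 2-colouring of $Q(p)$ would agree up to sign with the colouring of each of its cells, since cells are connected. The sign product along the boundary would then telescope to $+1$, whereas the face is negative.

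**Positions.** Suppose $T$ has a red minor of very large treewidth. Extend its branch sets to a partition of $V(T)$ into connected sets, contract them, and apply Fact F. We get a contraction $\pi:T\to\Gamma_N$, with $N$ as large as we wish, in which every fibre contains a red vertex. Call $\pi(\psi(v))$ the *position* of $v\in V(Q)$. Distances between positions are measured in the maximum norm.

Choose $\gamma$ such that $H$ is a minor of the $\gamma\times\gamma$ grid. Choose a square $\Omega$ of side $1000(\gamma+1)$ at distance more than $20$ from $\pi(h)$ and from the boundary. For $X\subseteq\Omega$, let $Q\langle X\rangle$ be the union of the graphs $Q(p)$ with $\pi(p)\in X$. The observations above and (4) give:

1. $Q\langle X\rangle$ is connected if $X$ is connected in the grid.
2. $Q\langle X\rangle$ contains every vertex with position in $X$, and all its positions are within distance $5$ of $X$.
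3. $Q\langle\{x\}\rangle$ contains an odd cycle for each $x\in\Omega$.
4. The ends of an edge of $Q$ have positions within distance $6$ if one of these positions is in $\Omega$.

**Trees.** Place the vertices of the $\gamma\times\gamma$ grid centrally in $\Omega$, spaced $1000$ apart. At each such vertex $a$, take the horizontal and vertical cross $X_a$ with arms of length $400$. Let $T_a$ be a spanning tree of $Q\langle X_a\rangle$. These trees are disjoint.

For a grid edge $ab$ with midpoint $o$, let $Q_{ab}$ be induced by the vertices of $Q$ with positions within distance $105$ of $o$. The graphs $Q_{ab}$ are disjoint, and $Q_{ab}$ meets no tree other than $T_a$ and $T_b$. Choose an odd cycle $C$ in $Q\langle\{o\}\rangle$. It avoids both trees.

**Linking the odd cycle.** In $Q_{ab}$, identify the vertices of $T_a$ to a vertex $a^*$, and those of $T_b$ to $b^*$. We claim that no single vertex $v$ separates $V(C)$ from $\{a^*,b^*\}$.

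Let $L_a$ and $L_b$ be the segments of length $100$ from $o$ to $X_a$ and $X_b$. The graph $Q\langle L_a\rangle$ connects $C$ to $T_a$ and avoids $T_b$, and symmetrically for $L_b$. So $v\ne a^*,b^*$, and $v$ must lie in both graphs. Its position is then within distance $5$ of $o$.

Since $Q$ is 2-connected, $Q-v$ has a path from $C-v$ to $T_a$. Follow it to the first vertex whose position $x$ has distance at least $50$ from $o$. That distance is at most $56$. Join $x$ to the outer end of $L_a$ by a grid path $L$ whose distance from $o$ stays between $50$ and $100$. Then $Q\langle L\rangle$ avoids $v$ and completes a connection to $T_a$ inside $Q_{ab}$. This proves the claim.

By Menger's theorem, there are disjoint paths from $C$ to $a^*$ and to $b^*$. Going around $C$ in the two directions gives two $T_a$–$T_b$ paths in $Q_{ab}$. They have the same ends and opposite parities, and their interiors avoid all the trees.

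**The odd minor.** Properly 2-colour each $T_a$, and fix a model of $H$ in the $\gamma\times\gamma$ grid whose branch sets are trees. For each grid edge in a branch tree, choose the path over which the colouring extends properly. For each grid edge representing an edge of $H$, choose the other path, and colour it so that only its last edge is monochromatic. This gives an odd $H$-minor in $Q$, a contradiction. ∎

## 7. Proof of Theorem 1

A graph with no odd $H$-minor has no odd $K_{|V(H)|}$-minor. Graphs of bounded order are handled directly. Otherwise apply Lemma 9, and construct a formulation for each block $Q$ of $G-A$ as follows.

- If $Q$ is bipartite, use its edge inequalities and variable bounds.
- Otherwise, if $Q$ has at most one vertex in $B$, recurse on the connected graph $Q-B$ and use Lemma 3(b).
- In the remaining case, outcome (b) holds and $Q$ is 2-connected. Recurse on the components of $Q-B$ and use Proposition 10.

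Glue the blocks by Lemma 3(a), and restore $A$ by Lemma 3(b).

The recursive calls are on subgraphs $G_i$ of $G$, which have no odd $H$-minor. Each lies in a component of $G-B$, so its order $n_i$ is at most $n/2$. The orders of the blocks sum to at most $2n$, so $\sum_i n_i\le2n$. For a constant $c=c(H)$, the size $s(G)$ of the formulation satisfies
$$s(G)\le cn^c+c\sum_i s(G_i).$$
Choose $d\ge c$ with $c\,2^{2-d}\le\frac12$. Since
$$\sum_i n_i^d\le2n(n/2)^{d-1}=2^{2-d}n^d,$$
induction gives $s(G)\le2cn^d$.

The recursion has depth at most $\log_2n$, and the total order at most doubles at each level. There are thus polynomially many calls, each taking polynomial time. Linear programming over the formulation gives the maximum weight of a stable set, and fixing the variables one at a time gives an optimal set. ∎

## References

1. D. Avis, H. R. Tiwary. On the extension complexity of combinatorial polytopes. *Math. Program.* 153 (2015).
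2. E. Balas. Disjunctive programming. *Ann. Discrete Math.* 5 (1979).
3. J. J. Bartholdi, J. B. Orlin, H. D. Ratliff. Cyclic scheduling via integer programs with circular ones. *Oper. Res.* 28 (1980).
4. S. Bianchi, G. Nasini, P. Tolomei, L. M. Torres. On dominating set polyhedra of circular interval graphs. arXiv:1712.07057.
5. M. Choi, M. Gorsky, G. Kim, C. McFarland, S. Wiederrecht. Odd-Cycle-Packing-treewidth: On the Maximum Independent Set problem in odd-minor-free graph classes. ICALP 2026; arXiv:2511.10019.
6. M. Conforti, S. Fiorini, T. Huynh, G. Joret, S. Weltge. The stable set problem in graphs with bounded genus and bounded odd cycle packing number. SODA 2020; arXiv:1908.06300.
7. M. Conforti, S. Fiorini, T. Huynh, S. Weltge. Extended formulations for stable set polytopes of graphs without two disjoint odd cycles. IPCO 2020; arXiv:1911.12179.
8. M. Cygan, P. Komosa, D. Lokshtanov, M. Pilipczuk, M. Pilipczuk, S. Saurabh, M. Wahlström. Randomized contractions meet lean decompositions. *ACM Trans. Algorithms* 17 (2021); arXiv:1810.06864.
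9. E. Demaine, M. Hajiaghayi, K. Kawarabayashi. Algorithmic graph minor theory: decomposition, approximation, and coloring. FOCS 2005.
10. E. Demaine, M. Hajiaghayi, K. Kawarabayashi. Decomposition, approximation, and coloring of odd-minor-free graphs. SODA 2010.
11. F. Eisenbrand, G. Oriolo, G. Stauffer, P. Ventura. The stable set polytope of quasi-line graphs. *Combinatorica* 28 (2008).
12. D. Eppstein. Diameter and treewidth in minor-closed graph families. *Algorithmica* 27 (2000).
13. J. Erde, D. Weißauer. A short derivation of the structure theorems for graphs with excluded topological minors. *SIAM J. Discrete Math.* 33 (2019).
14. S. Fiorini, G. Joret, S. Weltge, Y. Yuditsky. Integer programs with bounded subdeterminants and two nonzeros per row. *J. ACM* 72 (2025); arXiv:2106.05947.
15. S. Fiorini, S. Kober, C. McFarland. Odd faces as a parameter for maximum independent set in embedded graphs. arXiv:2611.21256; to appear in SODA 2027.
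16. F. Fomin, P. Golovach, D. Thilikos. Contraction obstructions for treewidth. *J. Combin. Theory Ser. B* 101 (2011).
17. M. Garey, D. Johnson. The rectilinear Steiner tree problem is NP-complete. *SIAM J. Appl. Math.* 32 (1977).
18. J. Geelen, B. Gerards, B. Reed, P. Seymour, A. Vetta. On the odd-minor variant of Hadwiger's conjecture. *J. Combin. Theory Ser. B* 99 (2009).
19. A. M. H. Gerards. A min-max relation for stable sets in graphs with no odd-$K_4$. *J. Combin. Theory Ser. B* 47 (1989).
20. M. Grohe, D. Marx. Structure theorem and isomorphism test for graphs with excluded topological subgraphs. *SIAM J. Comput.* 44 (2015).
21. C.-H. Liu, R. Thomas. Excluding subdivisions of bounded degree graphs. *J. Combin. Theory Ser. B* 134 (2019); arXiv:1407.4428.
22. R. K. Martin, R. Rardin, B. Campbell. Polyhedral characterization of discrete dynamic programming. *Oper. Res.* 38 (1990).
23. N. Robertson, P. Seymour. Graph minors XII: Distance on a surface. *J. Combin. Theory Ser. B* 64 (1995).
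24. N. Robertson, P. Seymour. Graph minors XIII: The disjoint paths problem. *J. Combin. Theory Ser. B* 63 (1995).
25. N. Robertson, P. Seymour. Graph minors XVI: Excluding a non-planar graph. *J. Combin. Theory Ser. B* 89 (2003).
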